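\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{asum}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\g}{\mathfrak g}
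\DeclareMathOperator{\sgn}{sgn}

\title{Ferromagnetic bonds between replicas:\\ supercritical sharpness and Gibbs states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van Engelenburg, Heeney and Lis recently proved subcritical sharpness for the spin models of Ellis, Monroe and Newman. We prove the supercritical half on $\Z^d$, $d\ge2$: the truncated two-point function of the plus state decays exponentially for every $\beta>\beta_c$. The result holds for all potentials that are convex in $\vp^2$. It was previously known only for the Ising model, and in particular it is new for the $\vp^4$ model. The proof rests on an exact formula for the truncated function in terms of two copies of the model glued along a random walk.

For the Ellis--Monroe--Newman class we also show, on every amenable transitive graph and at every temperature, that all invariant Gibbs states are mixtures of the plus and minus states. This settles a problem left open by the same authors, and it implies that the phase transition on $\Z^d$, $d\geq3$, is continuous.
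\end{abstract}
\tableofcontents

\section{Introduction}

\paragraph{Classical spin models.} Give each vertex of a graph a real spin $\vp_v$ with a priori law $e^{-P(s)}\dd s$, where the potential $P$ is even, and favour alignment through the weight $\exp(\beta\sum_{uv}\vp_u\vp_v)$. A quartic $P$ gives the $\vp^4$ model. The Ising model is the limit of two infinitely deep wells.

\paragraph{Phase transitions.} On $\Z^d$, $d\ge2$, a spontaneous magnetisation appears at some $\beta_c\in(0,\infty)$. Sharpness of this transition has two halves. The subcritical half is the exponential decay of $\langle\vp_x\vp_y\rangle$ for $\beta<\beta_c$. The supercritical half is the exponential decay, in the plus state and for $\beta>\beta_c$, of
\[
\langle\vp_x;\vp_y\rangle=\langle\vp_x\vp_y\rangle-\langle\vp_x\rangle\langle\vp_y\rangle .
\]
A related question is whether plus and minus are the only invariant pure phases. Here the shape of $P$ matters, since a potential with three wells can produce a first-order transition.

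\paragraph{Rigorous results.} Subcritical sharpness goes back to \cite{ABF} for the Ising and $\vp^4$ models; see also \cite{DT}. Van Engelenburg, Heeney and Lis \cite{EHL} proved it for the class $\Ec$ of Ellis, Monroe and Newman \cite{EMN}, and Panagiotis and Veitch \cite{PV2} for all potentials when the interaction has finite range. The supercritical half was proved for the Ising model by Duminil-Copin, Goswami and Raoufi \cite{DGR}. The invariant Gibbs states are known for the Ising model \cite{Bod,Rao} and the $\vp^4$ model \cite{GPPS1}.

\paragraph{Random currents and FK representations.} The proofs in \cite{DGR,Rao,GPPS1} use the switching lemma for random currents, which has no known counterpart for general $P\in\Ec$. FK representations exist for every $P$. The double cluster swapping of \cite{EHL} applies them to the sum and the difference of two replicas, and expresses $\langle\vp_x;\vp_y\rangle$ through connections in the percolation attached to the difference. Above $\beta_c$ one then needs a reason for this percolation to be strictly subcritical.

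\paragraph{A new representation.} We start from the same rotated pair, but expand one coordinate into the random walks of Brydges, Fr\"ohlich and Spencer \cite{BFS} and then \emph{rotate back}. If $P$ is convex in $\vp^2$, a walk leaves behind a ferromagnetic bond between the two replicas at each vertex it visits. We call these bonds \emph{rungs}. The outcome is
\[
\langle\vp_x;\vp_y\rangle=\sum_{\gamma:x\to y}\rho(\gamma)\,\bP_\gamma(\g\not\leftrightarrow\g'),\qquad \rho\ge0,\qquad\sum_\gamma\rho(\gamma)\le C .
\]
Here $\bP_\gamma$ is the FK representation of two replicas joined by rungs along $\gamma$, and $\g,\g'$ are their ghost vertices.

\paragraph{Two applications.} Both of our results exploit a ferromagnetic bond between replicas.
\begin{itemize}
\item Above $\beta_c$ each replica has a dense ghost cluster, and a long line of rungs is very likely to join the two. This gives supercritical sharpness.
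\item For $P\in\Ec$, four rotated replicas interact through a ferromagnetic four-body bond \cite{EMN}. A third phase would frustrate these bonds throughout the volume, whereas boundary conditions can only pay for frustration of surface order. This classifies the invariant Gibbs states.
\end{itemize}

\section{Main results}

Let $P:\R\to(-\infty,\infty]$ be even and such that $\dd\lambda(s)=e^{-P(s)}\dd s$ is a probability measure. The following is in force throughout.

\begin{asum}\label{asum}
For every $\alpha\ge0$ we have $\int e^{\alpha s^2}\dd\lambda(s)<\infty$.
\end{asum}

Let $\Gamma$ be an infinite, connected, locally finite graph with origin $o$, and let $\mathsf G$ be a countable transitive group of automorphisms. (Every transitive group has such a subgroup.) The couplings $J_{uv}\ge0$ are indexed by pairs of distinct vertices. They are $\mathsf G$-invariant, satisfy $|J|:=\sum_vJ_{ov}<\infty$, and the pairs with $J_{uv}>0$ connect $\Gamma$. By \emph{the model on $\Z^d$} we mean $J_{uv}=\one(u\sim v)$, with $\mathsf G$ the translations. There $|x|$ is the sup norm and $\Lambda_n=\{x:|x|\le n\}$.

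\begin{definition}
For finite $\Lambda\subset\Gamma$ and $\beta,h\ge0$, let $\langle\cdot\rangle_{\Lambda,\beta,h}$ be the probability measure proportional to
\[
\exp\Big(\beta\sum_{\{u,v\}\subset\Lambda}J_{uv}\vp_u\vp_v+h\sum_{v\in\Lambda}\vp_v\Big)\prod_{v\in\Lambda}\dd\lambda(\vp_v).
\]
\end{definition}

The Griffiths inequalities \cite{Gin} make all moments non-decreasing in $\Lambda,\beta,h$, and Lemma~\ref{lem:moment} in the appendix bounds them. Hence the limits
\[
\langle\cdot\rangle_{\beta,h}=\lim_{\Lambda\uparrow\Gamma}\langle\cdot\rangle_{\Lambda,\beta,h},\qquad \langle\cdot\rangle^0_\beta=\langle\cdot\rangle_{\beta,0},\qquad\langle\cdot\rangle^+_\beta=\lim_{h\downarrow0}\langle\cdot\rangle_{\beta,h}
\]
exist, weakly and for moments, and are invariant. Let $\langle\cdot\rangle^-_\beta$ be the image of $\langle\cdot\rangle_\beta^+$ under $\vp\mapsto-\vp$, and set $\beta_c=\inf\{\beta:\langle\vp_o\rangle^+_\beta>0\}$. On $\Z^d$ it is classical that $\langle\cdot\rangle^+_\beta$ coincides with the maximal regular Gibbs state of \cite{LP,PV1}, so this is also the critical point of \cite{PV2,GKPPS}.

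\begin{definition}
We write $P\in\Ec$ if, for some $A\in(0,\infty]$ and some convex $g:[0,A)\to\R$ with $g(0)=0$,
\[
P(s)=P(0)+\int_0^{|s|}g(t)\,\dd t\quad\text{for }|s|<A,\qquad P(s)=\infty\quad\text{for }|s|\ge A.
\]
We write $P\in\Bc$ if $P(s)=V(s^2)$ for a convex function $V:[0,\infty)\to(-\infty,\infty]$.
\end{definition}

The class $\Ec$ contains the $\vp^4$ and sinh-Gordon potentials, the square well, and even polynomials whose coefficients of degree at least four are non-negative. The class $\Bc$ is that of \cite{BFS}. Since $g(t)/t$ is non-decreasing, $\Ec\subset\Bc$. The example $(s^2-1)^4$ shows that the inclusion is strict. In \cite{EHL} the class $\Ec$ also includes the Ising model. We leave it out because all the statements below are known for it.

\subsection{Application I: Supercritical sharpness}

\paragraph{Background.} For $P\in\Ec$, \cite[Theorem 3]{EHL} gives finite susceptibility below $\beta_c$, exponential decay there if $J$ has finite range, and $\langle\vp_o\rangle_\beta^+\ge c(\beta-\beta_c)/\beta$ above $\beta_c$. Its authors raise the decay of truncated correlations above $\beta_c$ as an open problem.

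The closest result is due to Gunaratnam, Krachun, Panagiotis, Panis and Severo \cite{GKPPS}, following \cite{GPPS2} for $\vp^4$. They prove local uniqueness of large FK clusters for all $\beta>\beta_c$, and they note that exponential decay would follow from a conjectured exponential mixing property. That property is known only for the Ising model \cite{DGR,GPPS3}. For $h>0$, exponential decay is classical for models with the Lee--Yang property; see \cite{FR}.

\paragraph{Setup and result.}

\begin{theorem}\label{thm:sharp}
Consider the model on $\Z^d$, $d\ge2$, with $P\in\Bc$. For every $\beta\neq\beta_c$ there are $c,C>0$ such that
\[
0\le\langle\vp_x;\vp_y\rangle^+_\beta\le Ce^{-c|x-y|}\qquad\text{for all }x,y\in\Z^d.
\]
The same holds for $\langle\cdot\rangle_{\beta,h}$, for every $\beta\ge0$ and $h>0$.
\end{theorem}

The case $\beta<\beta_c$ of the display is \cite[Theorem 1.1]{PV2}, or \cite{EHL} for $P\in\Ec$. We prove the remaining cases.

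\paragraph{Proof strategy.} Away from $\gamma$, each layer of $\bP_\gamma$ has the local specification of the usual FK representation, so local uniqueness applies there. A Peierls argument brings both ghost clusters close to $\gamma$ at a number of places proportional to $|x-y|$. At each place they are joined through a rung with positive probability. No mixing estimate is needed. A walk that returns many times to a vertex can weaken the bonds there, and Lemma~\ref{lem:tech} shows that this is rare.

\subsection{Application II: Gibbs states}

\paragraph{Background.} In \cite{EHL} the difference $\langle\vp_x\vp_y\rangle^+_\beta-\langle\vp_x\vp_y\rangle^0_\beta$ is expressed through the coexistence of two infinite clusters. The authors expect it to vanish for all $P\in\Ec$, but leave this unproved. It is known to vanish for the Ising model on amenable transitive graphs \cite{Rao}, and for the $\vp^4$ model on transitive graphs of polynomial growth \cite{GPPS1}. For general $P$ on $\Z^d$ it vanishes for all but countably many $\beta$ \cite{GKPPS}.

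\paragraph{Setup and result.} Let $\Gc_\beta$ be the set of $\mathsf G$-invariant probability measures $\mu$ on $\R^\Gamma$ that have $\mu[\vp_o^2]<\infty$ and satisfy the DLR equations with parameters $\beta$ and $h=0$. It contains $\langle\cdot\rangle^0_\beta$ and $\langle\cdot\rangle^\pm_\beta$.

\begin{theorem}\label{thm:gibbs}
Let $\Gamma$ be amenable and $P\in\Ec$. For every $\beta\ge0$, each element of $\Gc_\beta$ is a convex combination of $\langle\cdot\rangle^+_\beta$ and $\langle\cdot\rangle^-_\beta$. In particular,
\[
\langle\cdot\rangle^0_\beta=\tfrac12\langle\cdot\rangle^+_\beta+\tfrac12\langle\cdot\rangle^-_\beta .
\]
\end{theorem}

The following consequence was known for the Ising and $\vp^4$ models \cite{ADS,GPPS1}.

\begin{corollary}\label{cor:cont}
For the model on $\Z^d$, $d\ge3$, with $P\in\Ec$, we have $\langle\vp_o\rangle^+_{\beta_c}=0$.
\end{corollary}

\paragraph{Proof strategy.} Suppose two ergodic states have magnetisations $m>m'\ge0$. Rotating one sample of the first and three of the second gives four fields whose means have signs $+,+,+,-$. The four-body bond prefers a positive product, so frustration occurs at a positive density of places. A concentration estimate shows that this density is zero.

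\begin{remark}
The case $\beta>\beta_c$ of Theorem~\ref{thm:sharp} uses the main result of the preprint \cite{GKPPS}, quoted below as Theorem~\ref{thm:LU}. This is the reason for working on $\Z^d$. Theorem~\ref{thm:gibbs} does not use it. We do not improve the exponent in the magnetisation bound of \cite{EHL}, and we do not treat continuity for $d=2$.
\end{remark}

\section{The representation}\label{sec:rep}

\subsection{Bond systems}

We first recall the Edwards--Sokal coupling \cite{ES} in a form that allows frustration (see \cite{New}). A \emph{bond system} on a finite set $I$ is a finite family of subsets $e\subset I$, called bonds. Each bond has a parameter $p_e\in[0,1]$ and a sign $\eta_e\in\{\pm1\}$. For $\sigma\in\{\pm1\}^I$ put $\sigma_e=\prod_{i\in e}\sigma_i$, and let
\[
\Zc^\eta=\sum_\sigma\prod_e\big(1-p_e+p_e\one(\sigma_e=\eta_e)\big).
\]
Up to the factor $e^K$, an interaction $\exp(K\eta_e\sigma_e)$ with $K\ge0$ is a bond with $p_e=1-e^{-2K}$.

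If $\Zc^\eta>0$, define a law on pairs $(\sigma,\omega)$, where $\omega$ is the set of \emph{open} bonds, by
\[
\PP^\eta(\sigma,\omega)=\frac1{\Zc^\eta}\prod_{e\in\omega}p_e\one(\sigma_e=\eta_e)\prod_{e\notin\omega}(1-p_e).
\]
The superscript $+$ stands for $\eta\equiv1$. Let $\Uc$ be the set of $\omega$ for which the equations $\sigma_e=\eta_e$, $e\in\omega$, have a solution.

\begin{lemma}\label{lem:bond}
\begin{enumerate}
\item[(i)] $\Zc^\eta/\Zc^+=\PP^+(\Uc)$, and $\omega$ has the same law under $\PP^\eta$ as under $\PP^+(\cdot\mid\Uc)$.
\item[(ii)] If $e\notin\omega$ and $\omega\cup\{e\}\in\Uc$, then $(1-p_e)\PP^\eta(\omega\cup\{e\})\ge\frac12p_e\PP^\eta(\omega)$. In particular, under $\PP^+$ and given all other bonds, $e$ is open with probability at least $p_e/2$.
\item[(iii)] $\EE^\eta[\sigma_i\mid\omega]\in\{-1,0,1\}$, and it is non-zero exactly when all solutions agree at $i$.
\end{enumerate}
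\end{lemma}
\begin{proof}
The equations are linear over the field with two elements. Their solution set is therefore empty or a coset of the solution group for $\eta\equiv1$. One more compatible equation at most halves it. Given $\omega$, the configuration $\sigma$ is uniform on it.
\end{proof}

\subsection{Rungs}

For the rest of this section $P\in\Bc$ and $\Lambda$ is finite. We allow arbitrary couplings $J_{uv}\ge0$ and fields $h_v\ge0$. For two configurations $\vp,\vp'$ we use the Ginibre rotation \cite{Gin}
\[
X=\frac{\vp+\vp'}{\sqrt2},\qquad Y=\frac{\vp-\vp'}{\sqrt2}.
\]
Put $W(r,u)=V(r+u)+V(r-u)$. Under $\lambda\otimes\lambda$ the pair $(X_v,Y_v)$ has density
\[
f_0(a,b)=\exp\Big(-W\big(\tfrac{a^2+b^2}2,|ab|\big)\Big).
\]
For $k\ge1$ define
\[
f_k(a,b)=\int_0^\infty\frac{t^{k-1}}{(k-1)!}\,f_0\big(\sqrt{a^2+2t},\,b\big)\,\dd t .
\]
Each $f_k$ is even in each argument. Convexity and Assumption~\ref{asum} imply that $V(s)-\alpha s$ is bounded below for every $\alpha>0$. Hence, for all $k\ge0$ and $\alpha>0$,
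\begin{equation}\label{eq:fk}
f_{k+1}(a,b)=\int_{|a|}^\infty s\,f_k(s,b)\,\dd s,\qquad f_k(a,b)\le C_\alpha(2\alpha)^{-k}e^{-\alpha(a^2+b^2)} .
\end{equation}

Changing the sign of $\vp'_v$ exchanges $X_v$ and $Y_v$, and $|X_v|>|Y_v|$ exactly when $\vp_v\vp'_v>0$. So the next lemma says that $f_k$ favours equal signs of the two replicas.

\begin{lemma}\label{lem:rung}
Let $k\ge1$ and $a>b>0$. Then $f_k(a,b)\ge f_k(b,a)$, with strict inequality if $f_k(a,b)>0$.
\end{lemma}
\begin{proof}
For $t>0$ put
\[
r=\tfrac{a^2+b^2}2+t,\qquad u_1=b\sqrt{a^2+2t},\qquad u_2=a\sqrt{b^2+2t},
\]
so that $0<u_1<u_2\le r$. The values of $f_0$ in the integrals defining $f_k(a,b)$ and $f_k(b,a)$ are $e^{-W(r,u_1)}$ and $e^{-W(r,u_2)}$. Convexity gives $W(r,u_1)\le W(r,u_2)$, which proves the first claim. Moreover, if these two numbers are finite and equal, then $V$ is affine on $[r-u_2,r+u_2]$.

Suppose that $f_k(a,b)=f_k(b,a)>0$. Then $W(r,u_1)=W(r,u_2)$ for almost every $t$, and the common value is finite for some $t_0$. Let $I$ be the maximal open interval that contains $r(t_0)$ and on which $V$ is affine. It is bounded, by Assumption~\ref{asum}. So there is a largest $t_1\ge t_0$ for which $[r-u_2,r+u_2]\subset\overline I$.

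For all $t$ slightly larger than $t_1$ we have $[r-u_1,r+u_1]\subset I$ but $[r-u_2,r+u_2]\not\subset\overline I$. Thus $W(r,u_1)<W(r,u_2)$ on an interval of values of $t$, a contradiction.
\end{proof}

For $k\in\{0,1,\dots\}^\Lambda$ define the unnormalised integrals
\[
[F]^\pm_k=\int F\,\exp\Big(\beta\sum_{\{u,v\}}J_{uv}(\vp_u\vp_v+\vp'_u\vp'_v)+\sum_vh_v(\vp_v\pm\vp'_v)\Big)\prod_vf_{k_v}(X_v,Y_v)\,\dd\vp_v\,\dd\vp'_v .
\]
Set $Z_k^\pm=[1]_k^\pm$ and $Z=Z_0^+=Z_0^-$.

Fix the absolute values $\xi=|\vp|$ and $\xi'=|\vp'|$. As a function of the signs, the weight in $[\cdot]^+_k$ is that of a bond system with $\eta\equiv1$ on two copies of $\Lambda$, which we call \emph{layers}. It has three kinds of bonds.
\begin{itemize}
\item \emph{Horizontal bonds} $uv$ have parameter $1-e^{-2\beta J_{uv}\xi_u\xi_v}$ in the first layer, and the same with $\xi'$ in the second.
\item \emph{Ghost bonds} are one-point bonds with parameters $1-e^{-2h_v\xi_v}$ and $1-e^{-2h_v\xi'_v}$. We draw them as edges to a vertex $\g$ for the first layer and to a different vertex $\g'$ for the second.
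\item A \emph{rung} joins the two copies of each $v$ with $k_v\ge1$. Its parameter is
\[
q_{k_v}(\xi_v,\xi'_v)=1-\frac{f_{k_v}(b,a)}{f_{k_v}(a,b)},\qquad a=\frac{\xi_v+\xi'_v}{\sqrt2},\quad b=\frac{|\xi_v-\xi_v'|}{\sqrt2}.
\]
By Lemma~\ref{lem:rung} it lies in $(0,1]$ almost surely.
\end{itemize}

For a walk $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\Lambda$, $n\ge0$, let $k(\gamma)_v=\#\{i:\gamma_i=v\}$ and $J_\gamma=\prod_{i<n}\beta J_{\gamma_i\gamma_{i+1}}$.

\begin{definition}
Let $\bP_\gamma$ be the following law of $(\xi,\xi',\omega)$. Sample $(\xi,\xi')$ from $[\cdot]^+_{k(\gamma)}/Z^+_{k(\gamma)}$, and then sample $\omega$ from the measure $\PP^+$ of the bond system above. For $x,y\in\Lambda$, define a measure on quadruples $(\gamma,\xi,\xi',\omega)$ by
\[
\bQ=\sum_{\gamma:x\to y}\rho(\gamma)\;\delta_\gamma\otimes\bP_\gamma,\qquad\rho(\gamma)=J_\gamma\,Z^+_{k(\gamma)}/Z .
\]
\end{definition}

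\subsection{Correlation functions}

\begin{proposition}\label{prop:id}
For all $x,y\in\Lambda$,
\begin{gather}
\langle\vp_x;\vp_y\rangle_{\Lambda,\beta,h}=\bQ(\g\not\leftrightarrow\g'),\label{eq:id}\\
\sum_{\gamma:x\to y}J_\gamma Z^+_{k(\gamma)}\le[X_xX_y]^+_0 .\label{eq:mass}
\end{gather}
\end{proposition}
\begin{proof}
In rotated variables the exponent is $\beta\sum J_{uv}(X_uX_v+Y_uY_v)$ plus a field term. That term is $\sqrt2\sum h_vX_v$ in $[\cdot]^+_k$ and $\sqrt2\sum h_vY_v$ in $[\cdot]_k^-$. By \eqref{eq:fk}, $af_k=-\partial_af_{k+1}$. Integrating by parts in $X_u$, as in \cite{BFS}, gives
\begin{align*}
[X_uX_y]^-_k&=\one(u=y)Z^-_{k+\delta_u}+\beta\sum_wJ_{uw}[X_wX_y]^-_{k+\delta_u},\\
[X_uX_y]^+_k&=\one(u=y)Z^+_{k+\delta_u}+\beta\sum_wJ_{uw}[X_wX_y]^+_{k+\delta_u}+\sqrt2h_u[X_y]^+_{k+\delta_u}.
\end{align*}
We iterate these identities, starting from $u=x$ and $k=0$.

Every monomial $F$ in $X,Y$ has $[F]_k^+\ge0$, as one sees by expanding the exponential and using that $f_k$ is even in each argument. Dropping the field terms and the remainder in the second identity therefore proves \eqref{eq:mass}.

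For the first identity, the bound in \eqref{eq:fk} shows that for all large $\alpha$ the remainder after $n$ steps is at most
\[
C(\alpha)\Big(\frac{\beta\max_u\sum_wJ_{uw}}{2\alpha}\Big)^n
\]
in absolute value, with $C(\alpha)$ independent of $n$. So the remainder tends to zero, and
\[
[X_xX_y]^-_0=\sum_{\gamma:x\to y}J_\gamma Z^-_{k(\gamma)} .
\]
Under $[\cdot]_0^-/Z$, the fields $\vp$ and $-\vp'$ are independent samples of $\langle\cdot\rangle_{\Lambda,\beta,h}$. Hence the left side equals $Z\langle\vp_x;\vp_y\rangle_{\Lambda,\beta,h}$.

Finally, $Z_k^-$ is obtained from $Z_k^+$ by setting $\eta_e=-1$ on the ghost bonds of the second layer. For these signs $\Uc=\{\g\not\leftrightarrow\g'\}$. Integrating Lemma~\ref{lem:bond}(i) over $(\xi,\xi')$ gives $Z^-_{k(\gamma)}=Z^+_{k(\gamma)}\bP_\gamma(\g\not\leftrightarrow\g')$, and \eqref{eq:id} follows.
\end{proof}

\part{Supercritical sharpness}

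In this part we consider the model on $\Z^d$ with $P\in\Bc$, and take $\Lambda=\Lambda_N$ and $x=0$. No constant depends on $N$ or $y$.

\section{Proof of Theorem \ref{thm:sharp}}

\subsection{Local uniqueness}

Let $B=\Lambda_{10L}$. A boundary condition $\#$ consists of a partition of the exterior vertex boundary of $B$ and of values $\xi_v\ge0$ on that boundary. Let $\Psi^\#_B$ be the law on pairs $(\xi,\omega)$, with $\xi\in[0,\infty)^B$ and $\omega$ a set of edges meeting $B$, that is proportional to
\[
2^{k^\#(\omega)}\prod_{uv\in\omega}2\sinh(\beta\xi_u\xi_v)\prod_{uv\notin\omega}e^{-\beta\xi_u\xi_v}\prod_{v\in B}\dd\lambda(\xi_v).
\]
The first two products run over edges meeting $B$, and $k^\#$ counts clusters after each part of the partition is wired.

Let $U(L)$ be the event that an open path crosses the annulus $\Lambda_{8L}\setminus\Lambda_L$, and that any two open paths crossing $\Lambda_{4L}\setminus\Lambda_{2L}$ are connected within $\Lambda_{8L}\setminus\Lambda_L$.

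\begin{theorem}[{\cite[main theorem]{GKPPS}}]\label{thm:LU}
Let $d\ge2$, and let $\lambda\ne\delta_0$ be even and satisfy Assumption~\ref{asum}. If $\beta>\beta_c$, then $\inf_\#\Psi^\#_{\Lambda_{10L}}(U(L))\to1$ as $L\to\infty$.
\end{theorem}

For $z\in\Z^d$, let $B_z$ and $U_z$ be the translates of $B$ and $U(L)$ by $Lz$. Suppose that $z\sim z'$ and that $U_z$ and $U_{z'}$ both occur. Their long crossings both cross $Lz+(\Lambda_{4L}\setminus\Lambda_{2L})$, so they are connected to each other.

\subsection{Regular vertices and positive field}

Call a vertex $v$ \emph{$\eps$-regular} if $\xi_v,\xi'_v\in[\eps,1/\eps]$ and, in case $v\in\gamma$, the rung at $v$ has parameter at least $\eps$. The next lemma is proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:tech}
Fix $\beta,h_0\ge0$. There is $C$ with the following property. For every $\delta>0$ there is $\eps\in(0,1)$ such that, for all $h\in[0,h_0]$ and $A\subset\Lambda$,
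\[
\bQ(\text{no vertex of $A$ is $\eps$-regular})\le C\delta^{|A|}.
\]
In particular, $\bQ$ has total mass at most $C$.
\end{lemma}

Let $\mathcal L(u,n)$ be the event that some self-avoiding path in $\Lambda$, starting at $u$ and having $n$ vertices, contains at least $n/2$ irregular vertices. If $\delta\le(8d)^{-2}$, a union bound gives
\begin{equation}\label{eq:paths}
\bQ(\mathcal L(u,n))\le C(2d)^n2^n\delta^{n/2}\le C2^{-n}.
\end{equation}

\begin{lemma}\label{lem:field}
For $\beta\geq0$ and $h>0$ there are $c_h,C_h>0$ such that, for all $R\ge1$,
\[
\bQ(\g\not\leftrightarrow\g',\ \gamma\not\subset\Lambda_R)\le C_he^{-c_hR}.
\]
\end{lemma}
\begin{proof}
Take $\delta=(8d)^{-2}$. If $\gamma$ leaves $\Lambda_R$ and $\mathcal L(0,R)$ fails, then $\gamma$ visits at least $R/2$ regular vertices. At each of them, the rung and the two ghost bonds form a path from $\g$ to $\g'$ whose parameters are at least $\min(\eps,1-e^{-2h\eps})$. These paths share no bond. By Lemma~\ref{lem:bond}(ii), given $(\gamma,\xi,\xi')$, the probability that none of them is open is exponentially small in $R$. Now add \eqref{eq:paths}.
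\end{proof}

Taking $R=|y|-1$ and using \eqref{eq:id} proves Theorem~\ref{thm:sharp} for $h>0$. The lower bound in the theorem also follows from \eqref{eq:id}.

\subsection{The ordered phase}

Let $\beta>\beta_c$. We need a rate that is uniform as $h\downarrow0$, and we obtain it by coarse graining in the manner of \cite{Pis}.

\paragraph{Step 1: parameters and sprinkling.} Let $\kappa\le(8d)^{-2}$ be a small constant depending only on $d$, to be fixed in Step 2. By Theorem~\ref{thm:LU}, choose $L$ so that $\Psi^\#_B(U(L)^c)\le\kappa/e$ for all $\#$. Let $\eps$ be given by Lemma~\ref{lem:tech} with $h_0=1$ and $\delta=\kappa/|B|$. Let
\[
\theta=\frac{\kappa}{2d|B|},\qquad 0<h\le\frac{\eps}{|B|}.
\]
Fix integers $R,\ell\ge1$, put $M=R+\ell+27$, and let $N\ge(M+11)L$. Constants without a subscript $h$ or $R$ do not depend on $h$, $R$ or $\ell$.

Mark each bond independently with probability $\theta$, and let $\tilde\omega$ be the set of open unmarked bonds. We keep the notation $\bQ$ for the enlarged measure. Let $\Fc$ be generated by $(\gamma,\xi,\xi',\tilde\omega)$.

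Given $\gamma,\xi,\xi'$ and the other bonds of $\omega$, a bond $e$ is open with some probability $\pi\ge p_e/2$. If we also condition on $\tilde\omega$, this probability becomes either $1$ or $\pi\theta/(1-\pi+\pi\theta)\ge\pi\theta$. Therefore
\begin{equation}\label{eq:sprinkle}
\text{given $\Fc$, $\omega$ dominates independent percolation with parameters $\theta p_e/2$.}
\end{equation}

\paragraph{Step 2: bad sites are rare.} Let $H=\{z:B_z\cap\gamma\ne\emptyset\}$. This set is connected, contains $0$, and has diameter at least $|y|/L$. Call $z\in\Lambda_M$ \emph{bad} if $B_z$ contains an irregular vertex, or if $z\notin H$ and $U_z$ fails in one of the two layers of $\tilde\omega$. Badness is $\Fc$-measurable. A bad site has at least one of four defects:
\begin{enumerate}
\item[(a)] $B_z$ contains an irregular vertex;
\item[(b)] $B_z$ contains a marked horizontal bond;
\item[(c)] $z\notin H$, $\xi\le1/\eps$ on $B_z$, and $U_z$ fails in the first layer of $\omega$;
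\item[(d)] the same as (c) for $\xi'$ and the second layer.
\end{enumerate}
Call a set \emph{separated} if its points are at mutual distance at least $23$. Any $j$ sites include a separated set of size at least $j/23^d$. We claim that, for each fixed defect and each separated $S\subset\Lambda_M$,
\begin{equation}\label{eq:defect}
\bQ(\text{every $z\in S$ has this defect})\le C\kappa^{|S|}.
\end{equation}
For (a), choose one vertex in each box and apply Lemma~\ref{lem:tech}. For (b), use the independence of the marks. By symmetry it remains to treat (c).

Fix $\gamma$ and $z\notin H$. On $B_z$ there are no rungs, and $f_0$ is the product density of the two replicas. Under $\bP_\gamma$, condition on all absolute values and bonds except $\xi|_{B_z}$ and the first-layer bonds meeting $B_z$. The conditioning induces a boundary condition $\#$, in which $\g$ and $\g'$ count as wired.

Sum out the first-layer ghost bonds in $B_z$. The remaining variables have the law $\Psi^\#_{B_z}$, tilted by the average of $\exp(h\sum_{v\in B_z}\xi_v\sigma_v)$ over the sign configurations compatible with the other open bonds. Each $\sigma_v$ averages to $0$ or $1$, so the tilt is at least $1$ by Jensen's inequality. When $\xi\le1/\eps$ on $B_z$, the tilt is at most $e^{h|B|/\eps}\le e$. So (c) has conditional probability at most $\kappa$. The conditioning determines whether the other sites of $S$ have defect (c), and \eqref{eq:defect} follows.

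Say that a set is \emph{$*$-connected} if it is connected by steps of sup norm one. Let $\mathcal P$ be the event that, for some $m\ge|y|/L$, there is a $*$-connected set of $m$ sites in $\Lambda_m\cap\Lambda_M$ of which at least half are bad. For given $m$ there are at most $C_d^m$ such sets. Choosing a separated subset with a common defect and using \eqref{eq:defect}, we get
\begin{equation}\label{eq:peierls}
\bQ(\mathcal P)\le\sum_{m\ge|y|/L}C_d^m\,2^m\cdot4C\kappa^{m/(8\cdot23^d)}\le C'\,2^{-|y|/L}
\end{equation}
once $\kappa=\kappa(d)$ is small enough.

\paragraph{Step 3: many contacts.} Suppose that $\gamma\subset\Lambda_R$, so that $H\subset\Lambda_{R+10}$, and that $\mathcal P$ fails. Let $\mathcal I$ consist of $\Z^d\setminus\Lambda_M$ and all sites joined to it by a nearest-neighbour path of sites that are neither bad nor in $H$. Let $K$ be the component of $\Z^d\setminus\mathcal I$ containing $H$.

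The set $K$ is finite and connected. Its complement is also connected, because $\mathcal I$ is connected and is adjacent to every component of $\Z^d\setminus\mathcal I$. The inner vertex boundary $\Pi$ of such a set is $*$-connected \cite{DP,Tim}. Since $\Pi$ has the same diameter as $K$, and $0\in K$, its size $m$ satisfies $m\ge|y|/L$ and $\Pi\subset\Lambda_m$.

Every site of $\Pi$ has a neighbour in $\mathcal I$, so it is bad or lies in $H$. As $\mathcal P$ fails, at least half of $\Pi$ is not bad. We can therefore choose, in an $\Fc$-measurable way, a separated set $S\subset H$ with
\[
|S|\ge\frac{|y|}{2\cdot23^dL},
\]
such that each $z\in S$ is not bad and has a neighbour $z'\in\mathcal I$.

From $z'$ there is a path to the boundary of $\Lambda_M$ along which local uniqueness holds in both layers of $\tilde\omega$. Also $Lz'+\Lambda_{8L}\subset B_z$. By the choice of $M$, each $z\in S$ thus has two properties:
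\begin{enumerate}
\item[(1)] all vertices of $B_z$ are regular, and one of them carries a rung;
\item[(2)] in each layer, a self-avoiding $\tilde\omega$-open path with $\ell$ vertices starts in $B_z$.
\end{enumerate}
We fix these paths $\Fc$-measurably. Their starting points lie in $\Lambda_{R+20L}$.

\paragraph{Step 4: joining the ghosts.} Suppose in addition that $\mathcal L(u,\ell)$ fails for all $u\in\Lambda_{R+20L}$. By \eqref{eq:paths}, this excludes mass at most $C_R2^{-\ell}$. Now condition on $\Fc$ and apply \eqref{eq:sprinkle} twice.

First, each path in (2) has at least $\ell/2$ regular vertices. So, except with probability $C_Re^{-c_h\ell}$, every one of these paths is attached in $\omega$ to the ghost of its layer.

Second, by (1), all horizontal bonds of $B_z$ and one rung in $B_z$ have parameter at least $\min(\eps,1-e^{-2\beta\eps^2})$. In the dominated percolation they are all open with probability at least some $c_1>0$, independently over $z\in S$. So, except with probability $(1-c_1)^{|S|}$, they are all open in $\omega$ for some $z\in S$.

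If both events occur, then $\g\leftrightarrow\g'$. Together with \eqref{eq:id}, Lemma~\ref{lem:field} and \eqref{eq:peierls}, this gives
\[
\langle\vp_0;\vp_y\rangle_{\Lambda_N,\beta,h}\le Ce^{-c|y|}+C_he^{-c_hR}+C_Re^{-c_h\ell}.
\]
Let $N\to\infty$, then $\ell\to\infty$, then $R\to\infty$, and finally $h\downarrow0$. Only the first term survives, and Theorem~\ref{thm:sharp} is proved.\qed

\section{A technical lemma}\label{sec:tech}

\begin{proof}[Proof of Lemma~\ref{lem:tech}]
Let $w_k(a,b)$ be the indicator that a vertex with $k$ visits and $(X_v,Y_v)=(a,b)$ is not $\eps$-regular. The unordered pair $\{\xi_v,\xi_v'\}$ depends only on $(|a|,|b|)$, so $w_k$ is even in each argument. By Lemma~\ref{lem:rung}, $w_k\to0$ almost everywhere on $\{f_k>0\}$ as $\eps\to0$.

Given $\delta'>0$, we can choose $\eps$ so that for all $k,m,n\ge0$,
\begin{equation}\label{eq:onesite}
\int a^mb^n\,w_kf_k\,\dd a\,\dd b\le\delta'\,2^{2k+m+n}\int a^mb^n\,f_k\,\dd a\,\dd b .
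\end{equation}
Indeed, both sides vanish unless $m$ and $n$ are even. For even $m,n$ the inequality is trivial if $\delta'2^{2k+m+n}\ge1$. Dominated convergence handles the finitely many remaining triples.

Let $s_v=2$ on $A$ and $s_v=1$ elsewhere. A tilde refers to the model with couplings $s_us_vJ_{uv}$ and fields $s_vh$. Expand the exponential in $[\cdot]^+_k$ as a power series in $X,Y$, which is justified by \eqref{eq:fk}. The coefficients are non-negative, and the tilde multiplies the coefficient of $\prod_vX_v^{m_v}Y_v^{n_v}$ by $\prod_vs_v^{m_v+n_v}$. Applying \eqref{eq:onesite} at every $v\in A$ gives
\[
\Big[\prod_{v\in A}w_{k_v}(X_v,Y_v)\Big]_k^+\le(\delta')^{|A|}\Big(\prod_vs_v^{2k_v}\Big)\tilde Z_k^+ .
\]
For a walk from $x$ to $y$ we have $J_\gamma\prod_vs_v^{2k(\gamma)_v}=s_xs_y\tilde J_\gamma$. Sum over $\gamma$ and use \eqref{eq:mass} for the tilde model:
\[
\bQ(\text{no vertex of $A$ is regular})\le4(\delta')^{|A|}\,\frac{[X_xX_y\,e^D]^+_0}{Z},
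\]
where
\[
D=\beta\sum_{\{u,v\}}(s_us_v-1)J_{uv}(\vp_u\vp_v+\vp_u'\vp_v')+h\sum_{v\in A}(\vp_v+\vp_v').
\]
Let $A'$ consist of $x$, $y$, $A$ and the neighbours of $A$ in $\Lambda$, so $|A'|\le(2d+1)|A|+2$. For some $b=b(d,\beta,h_0)$,
\[
|X_xX_y|e^D\le\exp\Big(b\sum_{v\in A'}\big(1+\vp_v^2+(\vp'_v)^2\big)\Big).
\]
The measure $[\cdot]_0^+/Z$ is the product of two copies of $\langle\cdot\rangle_{\Lambda,\beta,h}$. Lemma~\ref{lem:moment} therefore gives the bound $C(C_1\delta')^{|A|}$, with $C,C_1$ independent of $\delta'$. Take $\delta'=\delta/C_1$.
\end{proof}

\part{Gibbs states}

In this part $\Gamma$ is amenable, $P\in\Ec$ and $\beta>0$. The case $\beta=0$ is trivial.

\section{Frustration}

\subsection{Four replicas}

Following \cite{EMN}, we apply at each vertex the orthogonal map
\[
\begin{pmatrix}\psi^1\\\psi^2\\\psi^3\\\psi^4\end{pmatrix}
=\frac12\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\-1&1&1&-1\end{pmatrix}
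\begin{pmatrix}\vp^1\\\vp^2\\\vp^3\\\vp^4\end{pmatrix}.
\]
It sends $\lambda^{\otimes4}$ to the measure with density $e^{-Q}$, where
\[
Q(a,b,c,d)=\sum_{\substack{\epsilon\in\{\pm1\}^3\\\epsilon_1\epsilon_2\epsilon_3=-1}}P\Big(\frac{a+\epsilon_1b+\epsilon_2c+\epsilon_3d}2\Big).
\]
Since $P$ is even, $Q$ is unchanged when an even number of its arguments change sign. The weak inequality in the next lemma is the basis of the proof of the GHS inequality in \cite{EMN}.

\begin{lemma}\label{lem:EMN}
For $a,b,c,d>0$ we have $Q(a,b,c,d)\le Q(a,b,c,-d)$. The inequality is strict on a set of positive Lebesgue measure.
\end{lemma}
\begin{proof}
Interpolate $g$ linearly, with a very steep last piece if $A<\infty$. This shows that $P$ is a pointwise limit of functions $c_0+c_1s^2+\sum_j\alpha_j(|s|-t_j)_+^2$ with $\alpha_j,t_j>0$. The first two terms give equality. So it suffices to treat $P(s)=(|s|-t)_+^2$, for which $P'''=2\delta_t-2\delta_{-t}$. In this case
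\[
Q(a,b,c,-d)-Q(a,b,c,d)=\frac18\int_{-b}^b\!\int_{-c}^c\!\int_{-d}^dP'''\Big(\frac{a+s_1+s_2+s_3}2\Big)\dd s_3\,\dd s_2\,\dd s_1 .
\]
This is a positive multiple of $\varrho(2t-a)-\varrho(2t+a)$, where $\varrho$ is the density of a sum of three centred uniform variables. It is non-negative because $\varrho$ is even and unimodal.

If equality held almost everywhere, $\lambda^{\otimes4}$ would be invariant under $\psi^4\mapsto-\psi^4$. This map sends $\vp^1$ to $(\vp^1+\vp^2+\vp^3-\vp^4)/2$. By iteration and the central limit theorem, $\lambda$ would be Gaussian, contrary to Assumption~\ref{asum}.
\end{proof}

We use two settings. In both, $\xi^i=|\psi^i|$, which is almost surely positive, and $\sigma^i=\sgn\psi^i$. The set $\Lambda\subset\Gamma$ is finite.

\paragraph{Four replicas.} Let $\vp^1,\dots,\vp^4$ be independent samples of four elements of $\Gc_\beta$, and define $\psi$ as above. Let $\Fc_\Lambda$ be generated by $\xi$ and by $\psi$ outside $\Lambda$. The rotation preserves $\sum_i\vp^i_u\vp^i_v$. So, by the DLR equations, the signs in $\Lambda$ given $\Fc_\Lambda$ follow a bond system on $\Lambda\times\{1,2,3,4\}$ with these bonds:
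\begin{itemize}
\item \emph{horizontal bonds} $\{(u,i),(v,i)\}$, with sign $+1$ and parameter $1-\exp(-2\beta J_{uv}\xi_u^i\xi^i_v)$;
\item \emph{site bonds} $\{v\}\times\{1,2,3,4\}$, with sign $+1$ and parameter
\[
q_v=1-\exp\big(Q(\xi_v^1,\xi_v^2,\xi_v^3,\xi_v^4)-Q(\xi^1_v,\xi^2_v,\xi^3_v,-\xi^4_v)\big);
\]
\item \emph{boundary bonds} $\{(u,i)\}$, with sign $\sgn H^i_u$ and parameter $1-\exp(-2\xi_u^i|H^i_u|)$, where $H^i_u=\beta\sum_{v\notin\Lambda}J_{uv}\psi^i_v$.
\end{itemize}
By Lemma~\ref{lem:EMN}, $q_v\in[0,1]$. One-site marginals of Gibbs states are equivalent to $\lambda$, so $q_o>0$ with positive probability.

\paragraph{Two replicas.} Let $\vp,\vp'$ be independent samples of two elements of $\Gc_\beta$, and let $\psi^1=Y$ be the only layer. Now $\Fc_\Lambda$ also contains the field $X$. The signs follow a bond system with horizontal and boundary bonds only. This is Sheffield's cluster swapping \cite{She}.

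\medskip
In either setting, let $\bP_\Lambda$ be the joint law of the replicas and of the open bonds $\omega$.

\subsection{Frustration has density zero}

In a bond system, call $e$ \emph{pivotal} if $\omega\in\Uc$ but $\omega\cup\{e\}\notin\Uc$. The next lemma adapts the concentration argument of Aizenman, Kesten and Newman \cite{AKN}.

\begin{lemma}\label{lem:AKN}
For every bond system with $\Zc^\eta>0$ and every set $F$ of bonds,
\[
\EE^\eta\Big[\sum_{e\in F}p_e\one(e\text{ pivotal})\Big]\le\sqrt{\tfrac12|F|\log(\Zc^+/\Zc^\eta)} .
\]
\end{lemma}
\begin{proof}
Let $S_e=p_e\one(\sigma_e=1)-\one(e\in\omega)$ and $S=\sum_{e\in F}S_e$. Under $\PP^+$ and given $\sigma$, the bonds are independent and each $S_e$ is centred. Hoeffding's lemma gives $\EE^+[e^{tS}]\le e^{t^2|F|/8}$. By Jensen's inequality and Lemma~\ref{lem:bond}(i),
\[
\EE^+[S\mid\Uc]\le\inf_{t>0}\Big(\frac{t|F|}8+\frac1t\log\frac{\Zc^+}{\Zc^\eta}\Big)=\sqrt{\tfrac12|F|\log(\Zc^+/\Zc^\eta)} .
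\]

To compute the left side, write $\one(\Uc)=\one(\omega\cup\{e\}\in\Uc)+\one(e\text{ pivotal})$. The first term does not depend on the state of $e$, so its product with $S_e$ has mean zero.

If $e$ is pivotal, then $e$ is closed and $\sigma_e$ is constant on the solutions of the equations with signs $\eta$. Hence $\sigma_e=1$ on the solution group for $\eta\equiv1$, and $S_e=p_e$ under $\PP^+$. Thus $\EE^+[S_e\mid\Uc]=p_e\PP^+(e\text{ pivotal}\mid\Uc)=p_e\PP^\eta(e\text{ pivotal})$.
\end{proof}

Fix a radius $R$ and let $B(v,R)$ be the ball in $\Gamma$. Let $F_v$ be the set of horizontal and site bonds in $B(v,R)$ that have positive parameter.

\begin{proposition}\label{prop:frust}
In either setting, for all $R$ and $\zeta>0$ there is a finite $\Lambda\supset B(o,R)$ such that
\[
\bP_\Lambda(\omega\cup F_o\notin\Uc)\le\zeta .
\]
\end{proposition}
\begin{proof}
Let $\Lambda$ run through a F{\o}lner sequence, and put $\Lambda^\circ=\{v:B(v,R)\subset\Lambda\}$. Then $|\Lambda^\circ|/|\Lambda|\to1$. Since $J$ is summable, also $\sum_{u\in\Lambda,v\notin\Lambda}J_{uv}=o(|\Lambda|)$. Only boundary bonds can have a negative sign, so
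\[
\bE_\Lambda\big[\log(\Zc^+/\Zc^\eta)\big]\le2\sum_{u,i}\bE_\Lambda\big[\xi^i_u|H_u^i|\big]\le2\beta\sum_i\|\psi^i_o\|_2^2\sum_{u\in\Lambda,\,v\notin\Lambda}J_{uv}=o(|\Lambda|).
\]
There is $n=n(R)$ such that $|F_v|\le n$ and each bond lies in at most $n$ of the sets $F_v$. Apply Lemma~\ref{lem:AKN}, given $\Fc_\Lambda$, to $\bigcup_{v\in\Lambda^\circ}F_v$, and then use Jensen's inequality. This gives
\begin{equation}\label{eq:piv}
\sum_{v\in\Lambda^\circ}\bE_\Lambda[T_v]=o(|\Lambda|),\qquad\text{where }T_v=\sum_{e\in F_v}p_e\one(e\text{ pivotal}).
\end{equation}

Let $A_v\in\Fc_\Lambda$ be the event that all bonds of $F_v$ have parameter at least $\eps$. The probability $\alpha(\eps)$ of its complement does not depend on $v\in\Lambda^\circ$ or on $\Lambda$, and it tends to $0$ with $\eps$.

Suppose that $\omega\in\Uc$ and $\omega\cup F_v\notin\Uc$. Open the bonds of $F_v$ one at a time, and stop just before leaving $\Uc$. The resulting configuration $\omega'$ has a pivotal bond in $F_v$. The map $\omega\mapsto\omega'$ is at most $2^n$-to-one. On $A_v$, Lemma~\ref{lem:bond}(ii) gives $\PP^\eta(\omega')\ge(\eps/2)^n\PP^\eta(\omega)$. Hence
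\[
\bP_\Lambda(\omega\cup F_v\notin\Uc)\le\alpha(\eps)+(4/\eps)^n\eps^{-1}\,\bE_\Lambda[T_v].
\]
Choose $\eps$ with $\alpha(\eps)\le\zeta/2$. By \eqref{eq:piv}, the right side is at most $\zeta$ for some $\Lambda$ and some $v\in\Lambda^\circ$. Finally, move $v$ to $o$ by an element of $\mathsf G$.
\end{proof}

\section{Proof of Theorem \ref{thm:gibbs}}

Invariant events agree with tail events up to null sets. So the ergodic components of an element of $\Gc_\beta$ belong to $\Gc_\beta$ (see \cite[Chapter 14]{Geo}), and it suffices to identify the ergodic states.

\paragraph{Step 1: averages.} Work in either setting, with every replica sampled from an ergodic state. Let $m^i$ be the mean of $\psi^i_o$, and put
\[
d^i_w=\bE_\Lambda[\sigma^i_w\mid\Fc_\Lambda,\omega]\in\{-1,0,1\}.
\]
By Lemma~\ref{lem:bond}(iii), $d_w^i\ne0$ means that the open bonds force $\sigma_w^i=d_w^i$.

Fix a finite non-empty $A\subset\Gamma$ and $\zeta>0$. We claim that there is a finite convex combination $\pi$ of uniform measures on translates $gA$, $g\in\mathsf G$, such that
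\begin{equation}\label{eq:avg}
\Big\|\sum_w\pi_w\,\xi^i_wd^i_w-m^i\Big\|_{L^2(\bP_\Lambda)}\le\zeta\qquad\text{for all $i$ and all $\Lambda\supset\operatorname{supp}\pi$.}
\end{equation}
To see this, let $\mu_j$ be the laws of the replicas. Embed the functions $|A|^{-1}\sum_{w\in gA}\vp_w$, $g\in\mathsf G$, diagonally in $\bigoplus_jL^2(\mu_j)$. Their closed convex hull has a unique element of least norm. This element is invariant, so by ergodicity it is the vector of means $(\mu_j[\vp_o])_j$. Thus some $\pi$ has $\|\sum_w\pi_w\psi_w^i-m^i\|_2\le\zeta$ for all $i$. Taking conditional expectations gives \eqref{eq:avg}.

Given $\pi$, we always take $R$ so large that every point of $\operatorname{supp}\pi$ is joined to $o$ inside $B(o,R)$ by pairs with $J_{uv}>0$.

\paragraph{Step 2: the absolute magnetisation is unique.} Suppose that two ergodic states have different values of $|\mu[\vp_o]|$. After flipping signs if necessary, their means satisfy $m>m'\ge0$. Sample $\vp^1$ from the first state and $\vp^2,\vp^3,\vp^4$ from the second. Then
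\[
m^1=\frac{m+3m'}2>0,\qquad m^2=m^3=-m^4=\frac{m-m'}2>0 .
\]
Let $c>0$ be the probability that $q_o>0$. Use \eqref{eq:avg} with $A=\{o\}$ and $\zeta$ small. By Chebyshev's inequality, with probability at least $1-c/2$ there are $w_1,\dots,w_4\in\operatorname{supp}\pi$ with $d^i_{w_i}=\sgn m^i$.

On this event, any solution of the equations of $\omega\cup F_o$ has $\sigma_o^i=\sgn m^i$ for all $i$, and so $\sigma_o^1\sigma_o^2\sigma_o^3\sigma_o^4=-1$. If $q_o>0$, this violates the site bond at $o$, which belongs to $F_o$. Hence $\bP_\Lambda(\omega\cup F_o\notin\Uc)\ge c/2$ for every $\Lambda\supset B(o,R)$. This contradicts Proposition~\ref{prop:frust}.

\paragraph{Step 3: the magnetisation determines the state.} This step follows the idea of the uniqueness argument in \cite{She}. Let $\mu,\mu'$ be ergodic states with the same mean. Use two replicas and drop the layer index. Fix $A$ and $\zeta$, and take $\pi$ as in \eqref{eq:avg}, where now $m^1=0$.

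If $\omega\cup F_o\in\Uc$, then all non-zero $d_w$ with $w\in\operatorname{supp}\pi$ are equal. So \eqref{eq:avg} and the Cauchy--Schwarz inequality give
\[
\sum_w\pi_w\,\bE_\Lambda\big[\xi_w|d_w|\big]\le\zeta+\|\xi_o\|_2\,\bP_\Lambda(\omega\cup F_o\notin\Uc)^{1/2}.
\]
By Proposition~\ref{prop:frust}, the right side is at most $2\zeta$ for a suitable $\Lambda$. Some translate $gA\subset\Lambda$ then satisfies $\sum_{w\in gA}\bE_\Lambda[\xi_w|d_w|]\le2\zeta|A|$.

The set $\{w\in\Lambda:d_w=0\}$ is the union of the clusters that contain no open boundary bond. Changing the sign of $Y$ on this set preserves $\bP_\Lambda$ and exchanges $\vp$ and $\vp'$ there. The new first replica $\hat\vp$ therefore has law $\mu$, and
\[
|\hat\vp_w-\vp'_w|=\sqrt2\,\xi_w|d_w|\qquad\text{for }w\in\Lambda .
\]
By invariance, the marginals of $\mu$ and $\mu'$ on $A$ can be coupled at expected $\ell^1$ distance at most $2\sqrt2\,\zeta|A|$. Since $\zeta$ and $A$ are arbitrary, $\mu=\mu'$.

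\paragraph{Step 4: identification.} By Steps 2 and 3, the only ergodic states are one state $\nu$ of mean $m\ge0$ and its image under $\vp\mapsto-\vp$. The two coincide if $m=0$. The state $\langle\cdot\rangle^+_\beta$ is a mixture of them, so it equals $\nu$ as soon as $\langle\vp_o\rangle^+_\beta\ge m$.

Let $U=\beta\sum_{u\in\Lambda,v\notin\Lambda}J_{uv}\vp_u\vp_v$. Under $\nu$ and given the spins outside $\Lambda$, the spins in $\Lambda$ have density $e^U/\langle e^U\rangle_{\Lambda,\beta,0}$ with respect to $\langle\cdot\rangle_{\Lambda,\beta,0}$. By symmetry the denominator is at least $1$. The Jensen and Griffiths inequalities now give, for $h>0$,
\[
hm|\Lambda|-\nu[U]\le\log\nu\big[e^{h\sum_\Lambda\vp_u-U}\big]\le\log\big\langle e^{h\sum_\Lambda\vp_u}\big\rangle_{\Lambda,\beta,0}=\int_0^h\sum_{u\in\Lambda}\langle\vp_u\rangle_{\Lambda,\beta,s}\,\dd s\le h|\Lambda|\langle\vp_o\rangle_{\beta,h}.
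\]
Along a F{\o}lner sequence $\nu[U]=o(|\Lambda|)$. Thus $m\le\langle\vp_o\rangle_{\beta,h}$, and we let $h\downarrow0$. The formula for $\langle\cdot\rangle_\beta^0$ follows because this state is symmetric under $\vp\mapsto-\vp$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
We use the infrared bound as in \cite{ADS}. Let $0<\beta<\beta_c$. By the proof above, $\Gc_\beta$ consists of the single state $\langle\cdot\rangle^0_\beta$, which is ergodic and centred. By Lemma~\ref{lem:moment}, the measures on large tori have subsequential limits in $\Gc_\beta$, so they converge to this state.

The infrared bound \cite{FSS} then says that the Fourier transform of $x\mapsto\langle\vp_0\vp_x\rangle_\beta^0$ is the sum of an atom at the origin and a density bounded by $C_d/(\beta|p|^2)$. The atom vanishes by the ergodic theorem. Hence
\[
\Big\langle\Big(\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\vp_x\Big)^2\Big\rangle^0_\beta\le\frac{C_d}\beta\int_{[-\pi,\pi]^d}\Big|\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}e^{ip\cdot x}\Big|^2\frac{\dd p}{|p|^2}.
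\]
The left side is a supremum over finite volumes of continuous non-decreasing functions of $\beta$. It is therefore left-continuous, and the bound extends to $\beta=\beta_c$.

By Theorem~\ref{thm:gibbs}, the left side is unchanged if the free state is replaced by the plus state. So at $\beta_c$ it is at least $(\langle\vp_o\rangle^+_{\beta_c})^2$. For $d\ge3$, the right side tends to $0$ as $n\to\infty$ by dominated convergence.
\end{proof}

\appendix
\section{A moment bound}

Bounds of the following kind are standard \cite{Rue,BH,PV1}. We include a short proof that covers all summable couplings.

\begin{lemma}\label{lem:moment}
For all $b,\beta_0,h_0\ge0$ there is $C$ such that
\[
\Big\langle\exp\Big(b\sum_{v\in A}\vp_v^2\Big)\Big\rangle_{\Lambda,\beta,h}\le C^{|A|}
\]
for all finite $A\subset\Lambda$, $\beta\le\beta_0$ and $h\le h_0$. The same holds on the tori $(\Z/N\Z)^d$.
\end{lemma}
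\begin{proof}
We may assume $b\ge2$. Put $\hat J=J/|J|$. Given the other spins, $\vp_v$ has law proportional to $e^{Hs}\dd\lambda(s)$, where $H=h+\beta\sum_wJ_{vw}\vp_w$. The normalising constant is at least $1$, and
\[
Hs\le h_0|s|+\beta_0^2|J|^2s^2+\sum_w\hat J_{vw}\vp_w^2 .
\]
So there is $C_0\ge1$ such that, for $t=b+1$,
\[
\big\langle e^{t\vp_v^2}\,\big|\,(\vp_w)_{w\ne v}\big\rangle\le\Big(C_0\exp\sum_w\hat J_{vw}\vp_w^2\Big)^{t/(b+1)} .
\]
Jensen's inequality extends this to $0\le t\le b+1$. Thus, in bounding $\langle\exp\sum_wr_w\vp_w^2\rangle$, we may delete a coefficient $r_v\le b+1$. The price is a factor $C_0^{r_v/(b+1)}$ and an increase of each $r_w$ by $\hat J_{vw}r_v/(b+1)$.

Start from $r\in[0,b]^\Lambda$ and make this move once at every vertex. Each vertex receives at most $1$ in total, so all moves are allowed, and we end with some $r'\in[0,1]^\Lambda$. The total amount $T$ deleted satisfies $T\le\|r\|_1+T/(b+1)$, so $T/(b+1)\le\|r\|_1/2$. The round therefore costs at most $C_0^{\|r\|_1/2}$ and leaves $\|r'\|_1\le\|r\|_1/2$. Repeating it indefinitely gives the bound $C_0^{\|r\|_1}$. Take $r=b\one_A$.
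\end{proof}

\end{document}
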